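\documentclass[11pt]{article}
\usepackage[margin=2.8cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\Ps}{\mathbf{P}}
\newcommand{\Og}{\mathcal{O}}
\newcommand{\Car}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}

\title{On the Ceresa cycles of Fermat quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
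\maketitle

\begin{abstract}
Let $Y$ be a Fermat quotient of genus at least $2$, i.e.\ an Abelian cover of the complex projective line branched over three points. We prove that the Ceresa cycle of $Y$ has infinite order modulo algebraic equivalence unless $Y$ is hyperelliptic or one of the curves $y^3=x^4+x$, $y^3=x^4+1$, $y^3=x^5+1$. In those cases the cycle is known to be torsion, so the classification is complete. The proof has two parts. We first use the Cartier operator to construct an invariant of $1$-cycles in characteristic $p$, and derive from it a criterion for infinite order in characteristic $0$. For Fermat quotients, this criterion becomes a problem about lattice points in a triangle, which we then solve.
\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Background}
Let $Y$ be a complex curve of genus $g\geq 2$, embedded into its Jacobian $J$ by means of a divisor of degree $1$. The \emph{Ceresa cycle} of $Y$ is
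$$\kappa(Y):=[Y]-[-1]_\ast[Y]\in \CH_1(J).$$
It is homologically trivial, and its class modulo algebraic equivalence does not depend on the embedding. This class vanishes if $Y$ is hyperelliptic, and Ceresa \cite{Cer} showed that it has infinite order for a very general curve of genus $g\geq 3$. His argument uses degeneration and does not decide the matter for any given curve over $\overline{\Q}$.

The classical test cases are the \emph{Fermat quotients}, by which we mean the quotients of the curves $F_m\colon x^m+y^m=1$ by arbitrary subgroups of $\mu_m\times\mu_m$. These are precisely the Abelian covers of $\Ps^1$ unramified outside $\{0,1,\infty\}$, and they include all cyclic covers $y^m=t^a(1-t)^b$. Harris \cite{Har} proved that $\kappa(F_4)$ is not algebraically trivial, and Bloch \cite{BloL} that it has infinite order modulo algebraic equivalence. Kimura \cite{Kim} obtained the same conclusion for the Klein quartic. Otsubo \cite{Ots} verified algebraic non-triviality for $F_m$ with $4\leq m\leq 1000$, and Tadokoro \cite{Tad} for certain cyclic quotients. Their criteria for \emph{infinite order} ask that a hypergeometric value lie outside a cyclotomic field, which cannot be checked numerically. Eskandari--Murty \cite{EM} and Nemoto \cite{Nem} proved infinite order for many Fermat curves and quotients, but modulo \emph{rational} equivalence. Recently, Shnidman--Sweeting \cite{SS1,SS2} obtained non-vanishing results modulo algebraic equivalence for other curves, using semistable reduction and the tropical Ceresa class.

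Fermat quotients are also a source of unexpected vanishing. Beauville and Schoen \cite{BS} showed that the Ceresa cycle of the non-hyperelliptic curve $y^3=x^4+x$ is torsion modulo algebraic equivalence. Lilienfeldt and Shnidman \cite{LiS} found two further cyclic Fermat quotients with torsion Abel--Jacobi class. All three examples are covered by a vanishing criterion of Laga and Shnidman \cite{LS}. This leaves the following

\begin{question}
Which Fermat quotients have a Ceresa cycle of finite order modulo algebraic equivalence?
\end{question}

We shall give the complete answer.

\begin{theorem}\label{mainthm}
Let $Y$ be a Fermat quotient of genus at least $2$ with Jacobian $J$. The following are equivalent:\\
(i) $\kappa(Y)$ has finite order modulo algebraic equivalence,\\
(ii) $\kappa(Y)$ has finite order in $\CH_1(J)$ for some choice of the embedding,\\
(iii) $H^3(J,\Q)^{\Aut Y}=0$,\\
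(iv) $Y$ is hyperelliptic, or is isomorphic to one of the three curves
$$y^3=x^4+x,\qquad y^3=x^4+1,\qquad y^3=x^5+1.$$
\end{theorem}

The implications (iv)$\Rightarrow$(iii)$\Rightarrow$(ii)$\Rightarrow$(i) are known; our contribution is (i)$\Rightarrow$(iv). Its proof has the following ingredients:
\begin{itemize}
\item In characteristic $p$, two locally exact $1$-forms and a class in $H^1(\Og)$ determine a linear functional on $1$-cycles which vanishes on algebraically trivial ones (Theorem \ref{invthm}). It is built from a pairing due to Raynaud \cite{Ray}, and plays the part of the iterated integral in Harris's harmonic volume.
\item By specialisation, this functional can show that the order of a cycle in characteristic $0$ is infinite or divisible by $p$. We exclude the second possibility with the Merkurjev--Suslin theorem and a Frobenius element at a second, supersingular, prime.
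\item On a Fermat quotient, Raynaud's pairing has a closed formula. We show that it is non-zero for a suitable $p$ (possibly on a further quotient) in all cases not listed in (iv). The geometry of numbers reduces this to a short list, which is checked by hand.
\end{itemize}
As an application, we shall obtain the same classification for the higher Ceresa cycles $[W_n]-[-1]_\ast[W_n]$ considered in \cite{Nem,Ots,Tad}; see Corollary \ref{highercor}.

\subsection{Notation}
Unless further qualified, a \emph{curve} is smooth, projective, and geometrically connected. An affine equation stands for the curve birational to it. For an Abelian group $G$, we write $G\{p\}$ for its $p$-primary torsion subgroup. The least integer greater than or equal to $x\in\R$ is denoted by $\lceil x\rceil$.

\section{Exact differentials and $1$-cycles}
In this section, $k$ is an algebraically closed field of characteristic $p>0$. For a smooth projective variety $X$ over $k$, let $B(X)\subseteq H^0(X,\Omega^1_X)$ be the space of forms which are, locally for the Zariski topology, differentials of regular functions.

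\subsection{Raynaud's pairing}
Let $D$ be a curve over $k$. Recall that the Cartier operator $\Car$ on the rational differentials of $D$ is additive, satisfies $\Car(f^p\omega)=f\Car(\omega)$, and has the exact differentials as its kernel. It preserves regularity at each point and commutes with separable pull-back. Moreover, $\Car(t^{n-1}dt)$ equals $t^{n/p-1}dt$ if $p\mid n$ and vanishes otherwise. By the Cartier isomorphism \cite[Theorem 7.2]{Katz}, a regular differential lies in $B(D)$ if and only if it is annihilated by $\Car$.

For $\alpha,\beta\in B(D)$, choose $f\in k(D)$ with $\alpha=df$. Following \cite[4.1]{Ray}, we put
$$[\alpha,\beta]:=\Car(f\beta).$$

\begin{lemma}\label{bracketlem}
The differential $[\alpha,\beta]$ is independent of $f$ and regular on $D$. For every morphism of curves $\pi\colon D'\to D$, we have $[\pi^\ast\alpha,\pi^\ast\beta]=\pi^\ast[\alpha,\beta]$.
\end{lemma}
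\begin{proof}
Two choices of $f$ differ by a $p$-th power $h^p$, and $\Car(h^p\beta)=h\Car(\beta)=0$. Since $f$ can be chosen regular at any given point, $[\alpha,\beta]$ is regular. If $\pi$ is constant or inseparable, both sides of the last formula vanish. Otherwise, $\pi^\ast$ commutes with $\Car$.
\end{proof}

Now let $X$ be a smooth projective variety over $k$, and fix $\alpha,\beta\in B(X)$ and $\eta\in H^1(X,\Og_X)$. For an integral closed subscheme $Z\subseteq X$ of dimension $1$ with normalisation $\nu\colon \widetilde Z\to X$, put
$$\Phi(Z):=\langle \nu^\ast\eta,[\nu^\ast\alpha,\nu^\ast\beta]\rangle\in k,$$
where $\langle-,-\rangle$ is the Serre duality pairing of $\widetilde Z$. We extend $\Phi$ additively to all $1$-cycles. A finite morphism of curves $\pi$ satisfies $\langle\pi^\ast-,\pi^\ast-\rangle=(\deg\pi)\langle-,-\rangle$. Hence Lemma \ref{bracketlem} gives
\begin{equation}\label{pusheq}
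\Phi(\phi_\ast[D])=\langle \phi^\ast\eta,[\phi^\ast\alpha,\phi^\ast\beta]\rangle
\end{equation}
for every morphism $\phi\colon D\to X$ from a curve; if $\phi$ is constant, both sides are zero.

\subsection{Algebraic equivalence}
By a \emph{semistable family} over a curve $S$, we shall mean a flat projective morphism $\D\to S$ whose generic fibre is a curve and whose closed fibres are reduced with at worst nodal singularities.

\begin{lemma}\label{familylem}
Let $\D\to S$ be a semistable family over a curve $S$, and let $\phi\colon\D\to X$ be a morphism. Then $\Phi(\phi_\ast[\D_s])$ does not depend on $s\in S(k)$.
\end{lemma}
\begin{proof}
Let $U\subseteq\D$ be the smooth locus of $\D\to S$. Let $\D'$ and $U'$ be the base changes of $\D$ and $U$ along the absolute Frobenius of $S$, and let $q\colon\D'\to\D$ be the projection. Since $U\to S$ is smooth of relative dimension $1$, we have the relative Cartier operator
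$$\Car_{U/S}\colon F_{U/S\,\ast}\Omega^1_{U/S}\to\Omega^1_{U'/S};$$
see \cite[Theorem 7.2]{Katz}. It is $\Og_{U'}$-linear, annihilates exact forms, and commutes with base change. On the fibre over $s$, it equals $q_s^\ast\circ\Car$, where $q_s\colon\D'_s\to\D_s$ is the base change of the Frobenius automorphism of $k$.

Write $\alpha=df$ locally on $X$. Two such primitives differ by a $p$-th power, and $p$-th powers in $\Og_U$ come from $\Og_{U'}$. Since $\beta$ is locally exact, the local sections $\Car_{U/S}(\phi^\ast(f\beta))$ therefore glue to a section $\theta$ of $\Omega^1_{U'/S}$. The morphism $\D'\to S$ is again a semistable family. In particular, $\D'$ is a Cohen--Macaulay surface, $\D'\setminus U'$ is finite, and the dualising sheaf $\omega_{\D'/S}$ is invertible. Hence $\theta$ extends to a global section of $\omega_{\D'/S}$. Using the trace map of $\D'\to S$, we obtain
$$c:=\mathrm{tr}(q^\ast\phi^\ast\eta\cup\theta)\in H^0(S,\Og_S)=k.$$

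The dualising sheaf and the trace commute with base change, so $c$ can be computed on any closed fibre. Let $\nu\colon\bigsqcup_i D_i\to\D_s$ be the normalisation and let $\phi_i\colon D_i\to X$ be the induced maps. The regular forms $[\phi_i^\ast\alpha,\phi_i^\ast\beta]$ define a section $\vartheta$ of $\omega_{\D_s}$ via the inclusion $\nu_\ast\Omega^1_{\sqcup D_i}\subseteq\omega_{\D_s}$, which is compatible with the trace maps. The sections $\theta|_{\D'_s}$ and $q_s^\ast\vartheta$ agree on $U'_s$, and hence everywhere because $\D'_s$ is reduced. Therefore
$$c=\Big(\sum_i\langle\phi_i^\ast\eta,[\phi_i^\ast\alpha,\phi_i^\ast\beta]\rangle\Big)^p=\Phi(\phi_\ast[\D_s])^p$$
by (\ref{pusheq}), which proves the claim.
\end{proof}

\begin{theorem}\label{invthm}
The homomorphism $\Phi$ vanishes on algebraically trivial $1$-cycles. In particular, it factors through $\CH_1(X)$.
\end{theorem}
\begin{proof}
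The algebraically trivial $1$-cycles are generated by the differences $[W_{s_0}]-[W_{s_1}]$, where $S$ is a curve, $s_0,s_1\in S(k)$, and $W\subseteq X\times S$ is an integral surface dominating $S$ \cite[Section 10.3]{Ful}.

Choose a finite (possibly inseparable) morphism of curves $S'\to S$ such that the cycle of the generic fibre of $W\times_SS'$ has the form $\sum_i m_i\phi_{i\ast}[D_i]$. Here the $D_i$ are curves over $k(S')$, obtained by descending the normalisations of the reduced components of the geometric generic fibre. By stable reduction for maps, which holds in all characteristics \cite[Section 2]{AO}, we may enlarge $S'$ so that each $\phi_i$ extends to a morphism $\phi_i\colon\D_i\to X$ on a semistable family $\D_i\to S'$.

Consider the $2$-cycle $[W\times_SS']$ and the push-forward of $\sum_i m_i[\D_i]$ to $X\times S'$. They have the same generic fibre, and all their components dominate $S'$, so they are equal. Passing to the fibres over a point $s'$ with image $s\in S$ gives the equality of cycles
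$$[W_s]=\sum_i m_i\phi_{i\ast}[\D_{i,s'}];$$
see \cite[Proposition 1.4 and Lemma 1.7.2]{Ful}. Now apply Lemma \ref{familylem}.
\end{proof}

\section{A criterion for infinite order}
Let $Y$ be a curve of positive genus over a field, and let $o$ be a rational point, which we use to embed $Y$ into $J$. For $\emptyset\neq I\subseteq\{1,2,3\}$, let $\Delta_I$ be the image of the map $Y\to Y^3$ whose $i$-th component is the identity for $i\in I$ and the constant $o$ otherwise. The \emph{modified diagonal} of Gross and Schoen \cite{GS} is
$$\Delta(Y):=\sum_I(-1)^{3-\#I}[\Delta_I]\in\CH^2(Y^3).$$
We shall work with this cycle because it has codimension $2$. Its relation to $\kappa(Y)$ is well known, and we only need the following part of it.

\begin{lemma}\label{corrlem}
There is a correspondence $\Gamma\in\CH^3(J\times Y^3)$ such that $\Gamma_\ast[Y]=\Delta(Y)$ and $\Gamma_\ast\circ[n]_\ast=n^3\Gamma_\ast$ for all $n\in\Z$. In particular, $\Gamma_\ast\kappa(Y)=2\Delta(Y)$.
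\end{lemma}
\begin{proof}
Let $\mathcal P$ be the Poincar\'e bundle on $J\times Y$, normalised along $J\times\{o\}$. Let $\ell_1,\ell_2,\ell_3$ be the three pull-backs of $c_1(\mathcal P)$ to $J\times Y^3$, and put $\Gamma:=\ell_1\ell_2\ell_3$. The second formula follows from $([n]\times\mathrm{id})^\ast\mathcal P\cong\mathcal P^{\otimes n}$. On $Y\times Y^3$, with coordinates $y_0,\dots,y_3$, the class $\ell_i$ restricts to $\delta_i-\epsilon$, where $\delta_i:=[y_i=y_0]-[y_i=o]$ and $\epsilon:=[y_0=o]$. Since $\epsilon^2=\epsilon\delta_i=0$, the restriction of $\Gamma$ is $\delta_1\delta_2\delta_3$, whose push-forward to $Y^3$ is $\Delta(Y)$.
\end{proof}

Let $X$ be a smooth projective variety over a number field $K$. Bloch \cite{BloR} constructed a Galois-equivariant homomorphism
\begin{equation}\label{blocheq}
\CH^2(X_{\overline K})\{p\}\to H^3(X_{\overline K},\Q_p/\Z_p(2)),
\end{equation}
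which is injective by the theorem of Merkurjev and Suslin \cite[\S 18]{MS}; see also \cite{CTSS}. Bloch--Esnault \cite{BE} and Schoen \cite{Sch} used such control of torsion to prove that certain cycles are not divisible by $p$. We shall argue in the opposite direction, starting from non-divisibility.

\begin{theorem}\label{critthm}
Let $Y$ be a curve over a number field $K\subseteq\C$ with a rational point $o$. Let $p$ be a prime number such that\\
(a) $Y$ has good reduction at a place above $p$, and the geometric special fibre $Y_k$ carries forms $\alpha,\beta\in B(Y_k)$ with $[\alpha,\beta]\neq0$, and\\
(b) some $\sigma\in\Gal(\overline K/K)$ acts on $H^1(Y_{\overline K},\F_p)$ as a scalar $\lambda\neq1$.\\
Then $\Delta(Y_\C)$ and $\kappa(Y_\C)$ have infinite order modulo algebraic equivalence.
\end{theorem}
\begin{proof}
By Lemma \ref{corrlem}, it suffices to treat $\Delta$. A cycle over $\overline K$ which becomes algebraically trivial over $\C$ is already so over $\overline K$ \cite[Lemma 2.1]{LS}. Put $X:=Y_{\overline K}^3$, and let $G$ be the quotient of $\CH^2(X)$ by the subgroup of algebraically trivial classes. This subgroup is divisible, since it is generated by homomorphic images of Jacobians.

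\emph{Step 1: $\sigma$ fixes no non-zero element of $G\{p\}$.} By (a), the genus of $Y$ is positive, so the ring $H^\ast(X,\F_p)$ is generated in degree $1$. Hence $\sigma$ acts on $H^3(X,\F_p)$ as $\lambda^3$. It acts on $\F_p(-1)=H^2(Y_{\overline K},\F_p)$ as $\lambda^2$, and therefore on $H^3(X,\F_p(2))$ as $\lambda^{-1}$. The last group surjects onto the $p$-torsion of $H^3(X,\Q_p/\Z_p(2))$. Thus, if $\mu\in\Z$ lifts $\lambda^{-1}$, the operator $\sigma-\mu$ is locally nilpotent on $H^3(X,\Q_p/\Z_p(2))$. By (\ref{blocheq}), it is locally nilpotent on $\CH^2(X)\{p\}$, which surjects onto $G\{p\}$ by the divisibility noted above. A fixed element of $G\{p\}$ is therefore killed by a power of $1-\mu$. As $1-\mu$ is prime to $p$, that element is zero.

\emph{Step 2: there is a homomorphism $G\to k$ which does not vanish on $\Delta(Y_{\overline K})$.} By Serre duality, we can choose $\eta\in H^1(Y_k,\Og)$ with $\langle\eta,[\alpha,\beta]\rangle\neq0$. Let $\Phi$ be the homomorphism attached to the classes $\mathrm{pr}_1^\ast\alpha$, $\mathrm{pr}_2^\ast\beta$, $\mathrm{pr}_3^\ast\eta$ on $Y_k^3$. If $I\neq\{1,2,3\}$, one of these classes restricts to zero on $\Delta_I$. Hence
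$$\Phi(\Delta(Y_k))=\langle\eta,[\alpha,\beta]\rangle\neq0.$$
By Theorem \ref{invthm}, we may compose $\Phi$ with the specialisation map $\CH^2(X)\to\CH^2(Y_k^3)$ \cite[Section 20.3]{Ful}, which sends $\Delta(Y_{\overline K})$ to $\Delta(Y_k)$. The composition vanishes on every divisible subgroup because $pk=0$, so it factors through $G$.

Now suppose that $\Delta(Y_{\overline K})$ has finite order $p^sn$ in $G$, with $p\nmid n$. Since the cycle is defined over $K$, its multiple $n\Delta(Y_{\overline K})$ is an element of $G\{p\}$ fixed by $\sigma$. It vanishes by Step 1, which contradicts Step 2.
\end{proof}

\section{Differentials on Fermat quotients}
Put
$$\T:=\{u\in(\R/\Z)^3 : u_1+u_2+u_3=0\},\qquad \Pi:=\{u\in\R^3 : u_1+u_2+u_3=1\}.$$
For a finite subgroup $A\subseteq\T$, let $\Lambda_A\subseteq\Pi$ be its inverse image under the surjection $\Pi\to\T$. If $mA=0$, each $u\in\Lambda_A$ gives a function $z_u:=x^{mu_1}y^{mu_2}$ on $F_m$. In terms of $t:=x^m=1-y^m$, this function is $t^{u_1}(1-t)^{u_2}$. We let $Y_A$ be the quotient of $F_m$ by the subgroup of $\mu_m\times\mu_m$ which fixes all $z_u$. Its function field is generated by $t$ and the $z_u$, and every Fermat quotient is of this form.

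An inclusion $A'\subseteq A$ induces a finite morphism $Y_A\to Y_{A'}$. Permuting the coordinates of $\T$ amounts to permuting $0,1,\infty$, and does not change the complex curve $Y_A$ up to isomorphism. Finally, the quotient can be formed over $\Z[\mu_m,1/m]$. The order of the group is invertible there, so the quotient is smooth and projective, and its formation commutes with base change.

\begin{definition}
Let $p$ be an odd prime.\\
(i) A point $u\in\Pi$ is \emph{$p$-exact} if its coordinates are positive rational numbers with denominators prime to $p$, and
$$\lceil pu_1\rceil+\lceil pu_2\rceil+\lceil pu_3\rceil=p+1.$$
In this case, $P_u:=t^{\lceil pu_1\rceil-1}(1-t)^{\lceil pu_2\rceil-1}\in\F_p[t]$ has degree at most $p-2$. We let $Q_u$ be the polynomial of degree at most $p-1$ with $Q_u'=P_u$ and $Q_u(0)=0$.\\
(ii) Two $p$-exact points $u,v$ form a \emph{$p$-pair} if, after some simultaneous permutation of their coordinates, the coefficient $\gamma(u,v)$ of $t^{p-1}$ in $Q_uP_v$ is non-zero.\\
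(iii) We say that $A$ \emph{contains a pair} if $\Lambda_A$ contains a $p$-pair for some odd prime $p$.
\end{definition}

If a subgroup of $A$ contains a pair, then clearly so does $A$. With one exception, all our pairs will come from the following observation.

\begin{lemma}\label{pairlem}
Two $p$-exact points $u,v$ with $\lceil pu_i\rceil+\lceil pv_i\rceil=p$ for some $i$ form a $p$-pair.
\end{lemma}
\begin{proof}
We may assume that $i=1$. Then the term of lowest degree in $Q_uP_v$ is $t^{p-1}/\lceil pu_1\rceil$.
\end{proof}

\begin{proposition}\label{pairprop}
If $A$ contains a pair, then $\Delta(Y_A)$ and $\kappa(Y_A)$ have infinite order modulo algebraic equivalence.
\end{proposition}
\begin{proof}
Let $u,v\in\Lambda_A$ be a $p$-pair; we may assume that $\gamma(u,v)\neq0$. Push-forward along a finite morphism of pointed curves $Y\to Y'$ of degree $d$ sends $\Delta(Y)$ to $d\Delta(Y')$, and $\kappa(Y)$ to $d\kappa(Y')$. We may therefore assume that $A$ is generated by $u$ and $v$. Its exponent $m$ is then prime to $p$, and $m\geq3$. We regard $Y:=Y_A$ as a curve over $K:=\Q(\mu_m)$, with the image of $(1,0)\in F_m$ as base point, and verify the conditions of Theorem \ref{critthm}.

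(a) We work over $k=\overline{\F}_p$. Define $u^\ast$ by $u_i^\ast:=\lceil pu_i\rceil-pu_i$. No $pu_i$ is an integer, so the $u_i^\ast$ are positive. Their sum is $1$ because $u$ is $p$-exact. Since $u^\ast$ and $-pu$ have the same image in $\T$, we have $u^\ast\in\Lambda_A$. With $a:=mu_1^\ast$ and $b:=mu_2^\ast$, the form
$$\alpha_u:=z_{u^\ast}\frac{dt}{t(1-t)}=m\,x^{a-1}y^{b-1}\frac{dx}{y^{m-1}}$$
is regular on $F_m$, because $a,b\geq1$ and $a+b\leq m-1$. It is the pull-back of a form on $Y_k$. That form is regular as well, since the degree of $F_m\to Y_k$ is prime to $p$. By the definition of $u^\ast$, we have
$$\alpha_u=z_u^{-p}P_u(t)\,dt=d\big(z_u^{-p}Q_u(t)\big),$$
so $\alpha_u\in B(Y_k)$. The same applies to $v$. As $Q_uP_v$ has degree at most $2p-3$, we find
$$[\alpha_u,\alpha_v]=\Car\big((z_uz_v)^{-p}Q_uP_v\,dt\big)=\gamma(u,v)\frac{dt}{z_uz_v}\neq0.$$

(b) By Dirichlet's theorem, there is a prime $r$ with $r\equiv-1 \pmod m$ and $r\equiv1\pmod p$. A place of $K$ above $r$ has residue field $\F_{r^2}$, and the reduction of $Y$ there is dominated by the Hermitian curve $F_{r+1}$. The latter has genus $r(r-1)/2$ and $r^3+1$ points over $\F_{r^2}$, so it attains the Weil bound. Hence all eigenvalues of a geometric Frobenius element $\sigma$ on $H^1(Y_{\overline K},\Q_p)$ equal $-r$. Since Frobenius acts semisimply on the Tate module of an Abelian variety, $\sigma$ acts on $H^1(Y_{\overline K},\Z_p)$ as $-r$. It therefore acts on $H^1(Y_{\overline K},\F_p)$ as $-1\neq1$.
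\end{proof}

\noindent\textbf{Example.} The points $(1,1,2)/4$ and $(2,1,1)/4$ form a $3$-pair. On $F_4$ in characteristic $3$, we have $\alpha_u=dx/y^3=d(x/y^3)$, $\alpha_v=x\,dx/y^3$, and
$$[\alpha_u,\alpha_v]=\Car(x^2dx/y^6)=dx/y^2.$$
This recovers Bloch's theorem.

\medskip
\noindent\textbf{Remark.} By Theorem \ref{invthm} and Lemma \ref{corrlem}, the example also shows that $\kappa(F_4)$ is not algebraically trivial over $\overline{\F}_3$, where the Jacobian is a supersingular threefold. This is incompatible with the assertion in \cite{Gre} that homological and algebraic equivalence agree in codimension $2$ on supersingular Abelian varieties over $\overline{\F}_p$. We make no use of that paper. The calculation above and the proof of Theorem \ref{invthm} can be checked directly.

\section{Existence of pairs}
Call a finite subgroup $A\subseteq\T$ \emph{thin} if, after a permutation of the coordinates, one of the equations $2u_1=0$ or $u_1=u_2$ holds identically on $A$. Call it \emph{exceptional} if, after such a permutation, it is the full $3$-torsion subgroup $\T[3]$ or is generated by one of
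$$(3,1,5)/9,\qquad (4,3,5)/12,\qquad (5,3,7)/15.$$
The main result of this section is the following.

\begin{theorem}\label{combthm}
A finite subgroup of $\T$ which is neither thin nor exceptional contains a pair.
\end{theorem}

\subsection{Lattice width}
Let $N:=\#A$. In the coordinates $(u_1,u_2)$, the set $\Lambda_A$ is a lattice containing $\Z^2$ with index $N$. The \emph{width} of a compact convex set in $\Pi$ is the least length of its image under a non-constant affine function with integer values on $\Lambda_A$. Let $w$ be the width of the triangle $T:=\{u\in\Pi : u_1,u_2,u_3\geq0\}$.

\begin{lemma}\label{widthlem}
After a permutation of the coordinates, there are integers $0\leq a\leq b$ with $a+b=w$ such that $h:=bu_1-au_2$ maps $\Lambda_A$ onto $\Z$. Moreover,\\
(i) $3w^2\leq4N$,\\
(ii) for each $c\in\Z$, the points of $\Lambda_A$ on the line $h=c$ form an arithmetic progression with difference $(a,b,-w)/N$, and\\
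(iii) $\gcd(a,b)$ divides $N$, and if $\gcd(a,b)=1$, then $A$ is generated by $(a,b,-w)/N$.\\
If $w\leq2$, and in particular if $N\leq6$, then $A$ is thin.
\end{lemma}
\begin{proof}
A function realising the width maps $\Lambda_A$ onto $\Z$ by minimality. Subtract the middle one of its three values at the vertices of $T$. After a permutation and possibly a change of sign, it has the stated form.

The forms $n_1u_1+n_2u_2$ which are integral on $\Lambda_A$ make up a sublattice of index $N$ in $\Z^2$. The image of $T$ under such a form has length $\max(|n_1|,|n_2|,|n_1-n_2|)$. The unit ball of this norm has area $3$, so (i) is Minkowski's theorem. Claim (ii) holds because $h(\Lambda_A)=\Z$ and $\Lambda_A$ has covolume $1/N$.

For (iii), note that $h/\gcd(a,b)$ is a character of $\T$ which maps $A$ onto a group of order $\gcd(a,b)$. If this order is $1$, then $A$ lies in the kernel of $h$, which is the circle parametrised by $\tau\mapsto\tau(a,b,-w)$ for $\tau\in\R/\Z$. Finally, $w\leq2$ means that $(a,b)$ is $(0,1)$, $(0,2)$, or $(1,1)$.
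\end{proof}

We shall also use the theorem of Hurkens \cite{Hur} that a planar convex body without interior lattice points has width at most $1+2/\sqrt3$. Note that $1+2/\sqrt3<7/3$.

\subsection{Groups of order prime to $3$}

\begin{proposition}\label{primeto3prop}
If $3\nmid N$ and $A$ is not thin, then $A$ contains a pair.
\end{proposition}
\begin{proof}
For $i=1,2,3$, consider the open triangle
$$T_i:=\{u\in\Pi : u_i<\tfrac23,\ u_j<\tfrac13\text{ for both }j\neq i\}\subseteq T.$$
Points of $\Lambda_A\cap T_i$ are $3$-exact. By Lemma \ref{pairlem}, it is enough to show that $\Lambda_A$ meets two of the $T_i$. The closure of $T_i$ is a translate of $-\frac13T$, so it has width $w/3$. Hurkens's theorem therefore settles the case $w\geq7$. From now on, let $3\leq w\leq6$, and choose $(a,b)$ as in Lemma \ref{widthlem}. By part (i) of that lemma, $N\geq7,12,19,27$ for $w=3,4,5,6$, respectively.

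Suppose first that $\gcd(a,b)=1$, so that $A$ consists of the elements $\tau(a,b,-w)$ with $\tau\in\frac1N\Z$. For $\tau$ in the open intervals below, this element lifts to the indicated point of $T_i$.
\[
\begin{array}{c|c|c|c|c}
(a,b)&\text{interval}&\text{length}&\text{point}&i\\\hline
(1,2)&(2/9,1/3)&1/9&(\tau,2\tau,1-3\tau)&2\\
&(5/9,2/3)&1/9&(\tau,2\tau-1,2-3\tau)&1\\\hline
(1,3)&(1/12,1/9)&1/36&(\tau,3\tau,1-4\tau)&3\\
&(1/6,2/9)&1/18&(\tau,3\tau,1-4\tau)&2\\
&(5/12,4/9)&1/36&(\tau,3\tau-1,2-4\tau)&1\\\hline
(1,4)&(4/15,1/3)&1/15&(\tau,4\tau-1,2-5\tau)&3\\
&(8/15,7/12)&1/20&(\tau,4\tau-2,3-5\tau)&1\\\hline
(2,3)&(1/15,1/9)&2/45&(2\tau,3\tau,1-5\tau)&3\\
&(11/15,7/9)&2/45&(2\tau-1,3\tau-2,4-5\tau)&1\\\hline
(1,5)&(2/9,4/15)&2/45&(\tau,5\tau-1,2-6\tau)&3\\
&(5/18,1/3)&1/18&(\tau,5\tau-1,2-6\tau)&2
\end{array}
\]
We are done as soon as two of the intervals are longer than $1/N$. For the remaining $N$, the following two values of $N\tau$ give points in different intervals.
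\begin{itemize}
\item For $(1,2)$: $2,4$ if $N=7$; and $2,5$ if $N=8$.
\item For $(1,3)$: $3,6$ if $N=14$ or $28\leq N\leq35$; $3,7$ if $N=16$; $2,4$ if $19\leq N\leq23$; and $5,11$ if $N=25,26$.
\item For $(1,4)$: $6,11$ if $N=19,20$.
\item For $(2,3)$: $2,14$ if $N=19$; $2,15$ if $N=20$; and $2,17$ if $N=22$.
\end{itemize}
This leaves $(a,b)=(1,3)$ with $N=13$ or $N=17$. These groups contain the $5$-pairs $(2,6,5)/13$, $(6,5,2)/13$ and $(1,3,13)/17$, $(12,2,3)/17$, respectively.

Now suppose that $\gcd(a,b)>1$. Since this number divides $N$, there are four cases. We use Lemma \ref{widthlem} (ii), and note that no coordinate of a point of $\Lambda_A$ has a denominator divisible by $3$.

\emph{The case $(2,4)$.} The group $A$ contains the group generated by $(1,2,-3)/(N/2)$, and $N/2\geq14$. The first two rows of the table apply to this subgroup.

\emph{The case $(0,4)$.} Here $N\geq16$, so the values of $u_2$ on the line $u_1=1/4$ are spaced at most $1/4$ apart. This line meets $T_3$ where $1/12<u_2<1/3$, and $T_2$ where $1/12<u_3<1/3$. Both segments contain a point of $\Lambda_A$.

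\emph{The case $(0,5)$.} Here $N\geq20$, and the spacing is $5/N$. The line $u_1=3/5$ meets $T_1$ where $1/15<u_2<1/3$, so $\Lambda_A$ meets $T_1$. The line $u_1=1/5$ meets $T_3$ where $2/15<u_2<1/3$, and $T_2$ where $7/15<u_2<2/3$. This suffices if $N\geq25$. If $N=20$, the two segments contain the values $20u_2=3,4,5,6,12$, which represent all classes modulo $5$. Hence one of them meets $\Lambda_A$.

\emph{The case $(2,2)$.} Here $N\geq14$, and the spacing is $2/N$. The line $u_1=u_2$ meets $T_3$ where $1/6<u_2<1/3$, so $\Lambda_A$ meets $T_3$. For $1/12<\tau<1/6$, we have
$$(\tau+\tfrac12,\tau,\tfrac12-2\tau)\in T_1,\qquad(\tau,\tau+\tfrac12,\tfrac12-2\tau)\in T_2.$$
On either of these two lines, the points of $\Lambda_A$ are those for which $N\tau$ is an integer of one fixed parity. This suffices if $N\geq26$, and also if $N=20$ or $22$, where $N\tau=2,3$ are both available. If $N=14$, the substitution $\tau\mapsto\tau+1/2$ shows that the two lines have opposite parities, so $N\tau=2$ works on one of them. If $N=16$, either $N\tau=2$ works on the first line, or $A$ contains the $5$-pair $(9,1,6)/16$, $(6,6,4)/16$.
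\end{proof}

\subsection{The general case}
For $d\in\{3,6\}$, $M\geq1$, and $e\in\Z/d\Z$, we define subgroups of $\T$ of orders $dM$ and $3M$ by
\begin{align*}
A_d(M,e)&:=\{(x,y,-x-y)/dM : x=cM,\ y\equiv ce \!\!\pmod d\},\\
A'_3(M,e)&:=\{(x,y,-x-y)/3M : x-y=cM,\ y\equiv ce\!\!\pmod 3\}.
\end{align*}
Here $x,y,c$ range over the integers. Exchanging $u_2$ and $u_3$ in the first case, or $u_1$ and $u_2$ in the second, replaces $e$ by $-M-e$. Up to permutation, the exceptional groups are $A_3(3,0)$, $A_3(3,1)$, $A_3(4,0)$, and $A_3(5,0)$.

\begin{lemma}\label{largelem}
(i) If $M\geq8$ and $M\notin\{10,15,20\}$, then $A_3(M,e)$ contains a pair.\\
(ii) If $M\geq16$ and $M\neq20$, then $A_3'(M,e)$ contains a pair.
\end{lemma}
\begin{proof}
Let $p$ be the least prime $\geq5$ which does not divide $M$. If $p>5$, then $M>3p$. Indeed, $M\geq25$ if $p=7$, and $M\geq35$ if $p=11$. If $p\geq13$, then $M>35p/2$ by Bertrand's postulate. On each of the lines used below, the values of $u_2$ on $\Lambda_A$ form a progression with difference $1/M$.

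(i) Let $\delta\in\{1/3,2/3\}$ be the fractional part of $p/3$. We have $1/M<\delta/p$; for $p=5$, this follows from $M\geq8$. For each of $j=(p-1)/2$ and $j=(p+1)/2$, we can therefore find $u\in\Lambda_A$ with $u_1=1/3$ and $j-\delta<pu_2<j$. Then $l-\delta<pu_3<l$, where $l:=p+1-\lceil p/3\rceil-j$. We have $l\geq1$ because $\lceil p/3\rceil\leq(p-1)/2$. Both points are thus $p$-exact, and Lemma \ref{pairlem} applies to their second coordinates.

(ii) Here $M>3p$ in all cases. Choose $u\in\Lambda_A$ with $u_1=u_2$ and $1/2<pu_2<1$. It is $p$-exact, and $\lceil pu_3\rceil=p-1$. On the line $v_1=v_2+2/3$, choose $v\in\Lambda_A$ such that
$$pv=\Big(\frac{p-1}2+\frac p3+s,\ \frac{p-1}2-\frac p3+s,\ 1-2s\Big)\quad\text{with }0<s<\frac13.$$
Its coordinates are positive, $\lceil pv_1\rceil+\lceil pv_2\rceil=p$, and $\lceil pv_3\rceil=1$. Hence Lemma \ref{pairlem} applies to the third coordinates of $u$ and $v$.
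\end{proof}

\begin{proposition}\label{tripleprop}
If $3A$ is thin, then $A$ is thin, is exceptional, or contains a pair.
\end{proposition}
\begin{proof}
Assume that $A$ is not thin. After a permutation, either $u_1$ maps $A$ onto a group of order $d\in\{3,6\}$, or $u_1-u_2$ maps $A$ onto a group of order $d=3$. The kernel of either character in $\T$ is a circle with coordinate $u_2$. Let $M$ be the order of its intersection with $A$, so that $N=dM$. An element of $A$ on which the character equals $1/d$ has second coordinate $e/N$ for some integer $e$. Then $A=A_d(M,e)$ or $A=A_3'(M,e)$, respectively. We have $N\geq7$ by Lemma \ref{widthlem}, and we may replace $e$ by $-M-e$.

The following tables list a $p$-pair $u,v$ in each of the groups named.
\[
\begin{array}[t]{l|c|c|c}
A&p&Nu&Nv\\\hline
A_3(4,1)&5&(4,4,4)&(4,7,1)\\
A_3(5,2)&7&(5,2,8)&(5,8,2)\\
A_3(6,0)&5&(6,6,6)&(6,9,3)\\
A_3(6,1)&5&(6,7,5)&(6,10,2)\\
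A_3(7,0)&5&(7,6,8)&(7,12,2)\\
A_3(7,1)&5&(7,7,7)&(7,10,4)\\
A_3(10,0)&11&(10,12,8)&(10,15,5)\\
A_3(10,1)&11&(10,13,7)&(10,16,4)\\
A_3(15,0)&11&(15,18,12)&(15,24,6)\\
A_3(15,1)&11&(15,19,11)&(15,22,8)\\\hline
A_6(2,1)&5&(2,7,3)&(4,2,6)\\
A_6(2,2)&5&(2,2,8)&(2,8,2)\\
A_6(3,0)&5&(3,6,9)&(6,6,6)\\
A_6(3,1)&5&(3,1,14)&(3,13,2)\\
A_6(3,4)&5&(3,10,5)&(6,2,10)\\
A_6(4,0)&5&(4,6,14)&(4,12,8)\\
A_6(4,3)&5&(4,9,11)&(8,12,4)\\
A_6(5,0)&7&(10,12,8)&(15,12,3)\\
A_6(5,3)&7&(10,12,8)&(15,3,12)
\end{array}
\quad
\begin{array}[t]{l|c|c|c}
A&p&Nu&Nv\\\hline
A_3'(4,0)&5&(7,3,2)&(2,6,4)\\
A_3'(5,0)&7&(6,6,3)&(8,3,4)\\
A_3'(5,2)&7&(6,6,3)&(7,2,6)\\
A_3'(6,0)&5&(6,6,6)&(9,3,6)\\
A_3'(6,1)&5&(6,6,6)&(7,1,10)\\
A_3'(7,0)&5&(10,3,8)&(5,12,4)\\
A_3'(7,1)&5&(3,3,15)&(16,2,3)\\
A_3'(8,0)&5&(14,6,4)&(4,12,8)\\
A_3'(8,2)&7&(9,9,6)&(13,5,6)\\
A_3'(9,0)&5&(3,3,21)&(21,3,3)\\
A_3'(9,1)&5&(9,9,9)&(10,1,16)\\
A_3'(11,0)&5&(6,6,21)&(25,3,5)\\
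A_3'(11,2)&5&(6,6,21)&(26,4,3)\\
A_3'(13,0)&5&(6,6,27)&(29,3,7)\\
A_3'(13,1)&5&(6,6,27)&(31,5,3)\\
A_3'(15,0)&7&(18,18,9)&(24,9,12)\\
A_3'(15,1)&7&(18,18,9)&(25,10,10)
\end{array}
\]
Lemma \ref{pairlem} applies in every row except that of $A_3(5,2)$. In that row, the ceilings of $7u$ and $7v$ are $(3,1,4)$ and $(3,4,1)$. Hence $Q_uP_v=t^5(1-t)^3/3$ and $\gamma(u,v)=-1$.

It remains to see that the tables and Lemma \ref{largelem} cover all cases. Note that if $d=3$ and $M$ is even, then $2A$ is a group of the same family with parameter $M/2$.

\emph{The groups $A_3(M,e)$.} They are exceptional for $M=3$, for $M=4$ with $e\neq1$, and for $M=5$ with $e\neq2$. The table covers the other groups with $M\leq7$ or $M\in\{10,15\}$. The case $M=20$ follows from the case $M=10$, and Lemma \ref{largelem} (i) covers all further $M$.

\emph{The groups $A_6(M,e)$.} Such a group contains $A_3(M,e)$. We may therefore assume that $M\in\{2,3\}$, or that $M=4$ and $e\not\equiv1\pmod3$, or that $M=5$ and $e\not\equiv2\pmod3$. The groups $A_6(2,0)$ and $A_6(2,5)$ are thin, since they satisfy $2u_2=0$ and $u_2=u_3$, respectively. Up to $e\mapsto-M-e$, the others appear in the table.

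\emph{The groups $A_3'(M,e)$.} We have $A_3'(3,0)=\T[3]$. The groups $A_3'(3,1)$ and $A_3'(4,1)$ are generated by $(4,1,4)/9$ and $(5,1,6)/12$, so they are thin. The table covers the other groups with $M\leq9$ or $M\in\{11,13,15\}$. The cases $M=10,12,14,20$ follow by passing to $2A$, and Lemma \ref{largelem} (ii) covers all further $M$.
\end{proof}

\begin{lemma}\label{exclem}
If $3A$ is exceptional, then $A$ contains a pair.
\end{lemma}
\begin{proof}
If $3A=\T[3]$, then $A=\T[9]$ contains $A_3(9,0)$, and Lemma \ref{largelem} applies. Otherwise, we may assume that $3A=A_3(M,e)$ with $(M,e)$ equal to $(3,1)$, $(4,0)$, or $(5,0)$. Then $u_1$ maps $A$ onto a group of order $9$, so $\Lambda_A$ contains a point $v=(5M,y,4M-y)/9M$. Since $3v\in A_3(M,e)$, the number $y$ is an integer congruent to $5e$ modulo $3$. We may change $y$ by any multiple of $9$, because $A$ contains $(0,1,-1)/M$. Hence we may assume that $y$ is one of the values below.
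\[
\begin{array}{c|c|c|c}
(M,e)&y&p&u\\\hline
(3,1)&2,5,8&5&(3,1,5)/9\\
(4,0)&3,6,9&5&(4,6,2)/12\\
(5,0)&6,9,12&7&(5,6,4)/15
\end{array}
\]
In each case, $u$ lies in $\Lambda_{3A}\subseteq\Lambda_A$, both $u$ and $v$ are $p$-exact, and $\lceil pu_1\rceil+\lceil pv_1\rceil=p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{combthm}]
Suppose that $A$ is not thin and contains no pair. Then none of its subgroups $3^nA$ contains a pair. For large $n$, the order of $3^nA$ is prime to $3$, so this group is thin by Proposition \ref{primeto3prop}. Let $n\geq1$ be minimal such that $3^nA$ is thin. By Proposition \ref{tripleprop}, the group $3^{n-1}A$ is exceptional. If $n\geq2$, then $3^{n-2}A$ contains a pair by Lemma \ref{exclem}, which is impossible. Hence $n=1$ and $A$ is exceptional.
\end{proof}

\subsection{The classification}

\begin{proof}[Proof of Theorem \ref{mainthm}]
(i)$\Rightarrow$(iv): Write $Y=Y_A$. By Proposition \ref{pairprop} and Theorem \ref{combthm}, the group $A$ is thin or exceptional. If $2u_1=0$ on $A$, then $\C(Y)$ has degree at most $2$ over a rational function field $\C((1-t)^{1/M})$. If $u_1=u_2$ on $A$, then $Y$ is given by $z^N=t(1-t)$, which is quadratic in $t$. In both cases, $Y$ is hyperelliptic.

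The curve attached to $A_3(M,e)$ is $y^3=x^e(1-x^M)$, where $x^M=1-t$. For $(M,e)=(3,0)$ it has genus $1$, so this case does not occur. For $(3,1)$, $(4,0)$, and $(5,0)$, rescaling $x$ and $y$ gives the three curves in (iv).

(iv)$\Rightarrow$(iii): A hyperelliptic involution acts on $H^3(J,\Q)=\bigwedge^3H^1(Y,\Q)$ as $-1$. For the three other curves, recall that $H^1(Y_A,\C)$ is the sum of those characters $u\in A$ of the covering group which have no zero coordinate, each with multiplicity $1$; see \cite[Section 4.1]{Ots}. We must show that no three distinct such characters have sum zero. If they did, their first coordinates would be equal, and we may assume them to be $1/3$. The possible second coordinates are then
$$\{\tfrac19,\tfrac49,\tfrac79\},\qquad\{\tfrac14,\tfrac24,\tfrac34\},\qquad\{\tfrac15,\tfrac25,\tfrac35,\tfrac45\},$$
respectively. In none of these sets do three distinct elements have an integral sum.

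(iii)$\Rightarrow$(ii): By criterion (A) of Laga and Shnidman \cite{LS}, the cycle $\kappa(Y)$ is torsion in $\CH_1(J)$, for a suitable embedding, whenever $\Aut Y$ has no non-zero invariants in the primitive part of $H^3(J,\Q)$.

(ii)$\Rightarrow$(i) is clear.
\end{proof}

We end with an application to the subvarieties $W_n=Y+\dots+Y\subseteq J$, where there are $n$ summands. The passage from $n=1$ to general $n$ is a standard consequence of the Lefschetz formalism for Abelian varieties.

\begin{corollary}\label{highercor}
Let $Y$ be a non-hyperelliptic Fermat quotient of genus $g\geq3$, other than the three curves in Theorem \ref{mainthm} (iv). Then $\Delta(Y)$ and all the cycles $[W_n]-[-1]_\ast[W_n]$ with $1\leq n\leq g-2$ have infinite order modulo algebraic equivalence.
\end{corollary}
\begin{proof}
We have just seen that $Y=Y_A$ for a group $A$ containing a pair, so the claim for $\Delta(Y)$ is Proposition \ref{pairprop}.

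We now work modulo algebraic equivalence and with rational coefficients. Write $[Y]=\sum_{s\geq0}Y_{(s)}$ for the Beauville decomposition, in which $[j]_\ast Y_{(s)}=j^{2+s}Y_{(s)}$ and $Y_{(0)}=\Theta^{g-1}/(g-1)!$; see \cite{BeaJ}. Lemma \ref{corrlem} gives $\Delta(Y)=\Gamma_\ast Y_{(1)}$, so $Y_{(1)}\neq0$. The Pontryagin product with $Y_{(0)}$ is the lowering operator of a locally finite action of $\mathfrak{sl}_2$ by correspondences, for which $Y_{(1)}$ has weight $g-3$ \cite{BeaS}. Hence $Y_{(0)}^{\ast(n-1)}\ast Y_{(1)}\neq0$ for $n-1\leq g-3$. Since $n![W_n]=[Y]^{\ast n}$, the component with $s=1$ of $n!([W_n]-[-1]_\ast[W_n])$ is $2n\,Y_{(0)}^{\ast(n-1)}\ast Y_{(1)}$. The claim follows.
\end{proof}

\end{document}
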